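\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conjecture}[thm]{Conjecture}

\renewcommand{\O}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\rR}{\mathrm R}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\gr}{\operatorname{gr}^{\mathrm M}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}

\begin{document}

\title{Local weight-monodromy without tilting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
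Hansen and Zavyalov used perfectoid spaces to show that the $\ell$-adic nearby cycles of a $p$-adic formal scheme with smooth generic fiber are monodromy-pure, provided that the generic fiber has \'etale coordinates locally on the formal scheme. We give a short proof within the \'etale cohomology of schemes. A covering result for smooth affine varieties then removes the hypothesis on coordinates, which proves their local weight-monodromy conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the third of the three main results of Hansen and Zavyalov in \cite{HZ}, the local weight-monodromy theorem. We give a simpler proof of it, in which an explicit lift of Frobenius on a polynomial ring takes the place of perfectoid geometry. In the last section, which is not needed for that proof, we extend the theorem to all formal models.

\subsection{Weight-monodromy for nearby cycles}

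Let $K$ be a finite extension of $\Q_p$, and let $\ell\neq p$ be a prime. For a family of varieties over a curve over a finite field, Gabber showed that the monodromy filtration on the nearby cycles of a pure sheaf is a shift of the weight filtration (see \cite[\S 5.1]{BB}). The following analogue in mixed characteristic is \cite[Conjecture 1.4.2]{HZ}.

\begin{conjecture}\label{conj}(Local Weight-Monodromy Conjecture)
If an admissible formal $\O_K$-scheme $\X$ has smooth generic fiber, then $\rR\Psi_\X\Q_\ell$ is monodromy-pure of weight $0$ (see Definition~\ref{defn:pure}).
\end{conjecture}

Hansen and Zavyalov proved the following case \cite[Theorem 1.4.3]{HZ}.

\begin{thm}\label{intro:main}(Theorem~\ref{thm:main})
Conjecture~\ref{conj} holds for $\X$ if every point of $\X$ has an \'etale neighborhood $\mathfrak U$ whose generic fiber $\mathfrak U_\eta$ is \'etale over a closed unit polydisc $\mathbf D^d_K$.
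\end{thm}

Their argument, the only earlier one we know, adapts Scholze's proof of the weight-monodromy conjecture for complete intersections \cite{Sch}. They pass to a model with reduced special fiber, make the map to the disc finite \'etale, pull it back to the perfectoid disc, tilt, algebraize, and apply Gabber's theorem.

Our proof has three steps. Let $\pi$ be a uniformizer of $K$.
\begin{enumerate}
\item Take a scheme of finite type over $\O_K[t]$ that is smooth over $\O_K[t^{\pm1}]$. For $e\gg0$, its fibers over $t^e=\pi$ and over $\pi=0$ have the same nearby cycles, after finite extensions of the ground fields. So Gabber's theorem applies to both (Proposition~\ref{prop:ramified}).
\item Every finitely generated algebra between $\O_K[x_1,\dots,x_n]$ and $K[x_1,\dots,x_n]$ has finite covers that lie in \emph{one} such family, for arbitrarily large $e$ (Lemma~\ref{lemma:frobenius}). This is the key point, and it follows from the congruence that defines a lift of Frobenius.
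\item Taylor's formula reduces Theorem~\ref{intro:main} to such algebras (Lemma~\ref{lemma:tube}).
\end{enumerate}

\begin{rmk}
Like \cite{HZ}, we use Gabber's theorem and Huber's comparison of algebraic and analytic nearby cycles. We do not use perfectoid spaces, tilting, almost purity, finite \'etale maps to discs, the reduced fiber theorem, Elkik's algebraization, analytic trace maps, or weights over non-discretely valued fields. In exchange, step (1) quotes two general theorems on the \'etale cohomology of schemes: Orgogozo's base change theorem \cite{Org}, and absolute purity for a regular divisor in a regular scheme of dimension two. Neither concerns weights. Steps (2) and (3) are elementary. From \cite{HZ} we take only the formulation of the problem.
\end{rmk}

The coordinates in Theorem~\ref{intro:main} serve only to make the cotangent bundle stably free. We show that every smooth affine variety in characteristic $0$ has a smooth finite cover with this property (Proposition~\ref{prop:cover}). Combined with Elkik's theorem, this gives the following statement, which to our knowledge is new.

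\begin{thm}\label{intro:all}(Theorem~\ref{thm:all})
Conjecture~\ref{conj} holds.
\end{thm}

\begin{rmk}
Several of our ideas have precedents. Thickening a complete intersection to a tube, extracting $p$-power roots of the coordinates, and concluding in characteristic $p$ is Scholze's strategy \cite{Sch}; Lemma~\ref{lemma:frobenius} plays the role of his approximation lemma. Splitting off the nearby cycles by a trace is the mechanism of \cite{HZ}. Step (1) is in the spirit of the close local fields of Krasner and Deligne \cite{Del84}. Frobenius is used to spread information out from a neighborhood of characteristic $p$ in \cite{LBV}, and K.\,Ito \cite{Ito} used Orgogozo's theorem to prove local constancy results in rigid geometry. Lemma~\ref{lemma:tube} is a variant of Kiehl's tubular neighborhood theorem \cite{Kie}. Proposition~\ref{prop:cover} uses the slicing argument of Kresch and Vistoli \cite{KV}, and its $K$-theory calculation was suggested by Adams's work on $J(X)$ \cite{Ada}.
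\end{rmk}

\subsection{Terminology}

We write $\O=\O_K$, and $k=\F_q$ for its residue field. Admissible formal $\O$-schemes are flat and topologically of finite presentation. For an $\O$-algebra $A$, we write $\widehat A$ for its $\pi$-adic completion and $A_K$ for $A[1/\pi]$. The letter $x$ stands for a tuple $(x_1,\dots,x_n)$. The strict henselization of a local ring $R$ is $R^\sh$. We put
\[
\O_e=\O[t]/(t^e-\pi)\quad(1\le e<\infty),\qquad \O_\infty=k[t]^{\mathrm h}_{(t)}.
\]
All of these are henselian discrete valuation rings with uniformizer $t$ and residue field $k$.

\section{Monodromy-pure nearby cycles}

In this section we recall the property to be proved, list its formal properties, and state Gabber's theorem. The definitions apply equally over $\O_\infty$ and its finite separable extensions.

\subsection{Definition and permanence properties}

The complex $\Psi=\rR\Psi_\X\Q_\ell$ is a constructible complex on the geometric special fiber of $\X$, with a compatible action of the Galois group $G_K$. Let $I\subset G_K$ be the inertia group and $t_\ell\colon I\to\Z_\ell(1)$ the tame character. On each perverse cohomology sheaf $\mathcal P$ of $\Psi$, an open subgroup of $I$ acts by $g\mapsto\exp(t_\ell(g)N)$ for a nilpotent map $N\colon\mathcal P\to\mathcal P(-1)$. We write $\gr_j\mathcal P$ for the graded pieces of the monodromy filtration of $N$ (see \cite[(1.6.1)]{Del80}). A lift $\Phi\in G_K$ of the geometric Frobenius descends them to the special fiber, where weights are defined.

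\begin{defn}\label{defn:pure}(\cite[Definition 2.7.1]{HZ})
The complex $\Psi$ is \emph{monodromy-pure of weight $0$} if $\gr_j{}^p\mathcal H^i(\Psi)$ is pure of weight $i+j$ for all $i$ and $j$.
\end{defn}

\begin{rmk}\label{rmk:extension}
This condition implies that $\Psi$ is mixed, and it is \'etale local on $\X$. It depends only on the action of an open subgroup of $I$ and of a positive power of $\Phi$. Moreover, $I$ acts on the graded pieces through a finite quotient, so any two choices of $\Phi$ have a common power there. Hence the condition is independent of $\Phi$, and it holds over $K$ if and only if it holds over a given finite separable extension.
\end{rmk}

It is convenient to work with rings. Let $A$ be a finitely generated algebra over $\O$ or over some $\O\langle x\rangle$, and let $\Psi_A$ be the nearby cycles of $\Q_\ell$ for the scheme $\Spec A$ over $\O$, as in \cite[Exp.\,XIII]{SGA7}. Huber's comparison theorem \cite[Theorem 3.5.13]{Hub}, applied over each finite extension of $K$, identifies $\Psi_A$ Galois-equivariantly with the nearby cycles of $\Spf\widehat A$. In particular, $\Psi_A$ depends only on $\widehat A$. We call $A$ \emph{good} if $\Psi_A$ is monodromy-pure of weight $0$.

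\begin{lemma}\label{lemma:formal}
Let $A$ and $A'$ be algebras as above.
\begin{enumerate}
\item If $A\langle y_1,\dots,y_c\rangle$ is good, then so is $A$.
\item Let $A\to A'$ be a surjection such that $\Spec A'_K$ is open in $\Spec A_K$. If $A$ is good, then so is $A'$.
\item Let $A\to A'$ be a finite map such that $A'_K$ is locally free of constant rank $r>0$ over $A_K$. If $A'$ is good, then so is $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), smooth base change shows that $\Psi_{A\langle y\rangle}=\Psi_{A[y]}$ is the pullback of $\Psi_A$ to an affine space over the special fiber. In (2) and (3), let $f$ be the map of special fibers. In (2), $f_*\Psi_{A'}$ is a direct summand of $\Psi_A$, because $A'_K$ is a direct factor of $A_K$. In (3), the trace for the finite flat map of generic fibers \cite[Exp.\,XVII, 6.2.3]{SGA4} gives maps $\Psi_A\to f_*\Psi_{A'}\to\Psi_A$ whose composite is multiplication by $r$. So $\Psi_A$ is a direct summand of $f_*\Psi_{A'}$.

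These pullbacks and pushforwards are Galois-equivariant and perverse $t$-exact up to shift, so they commute with $\gr_j$. Finite pushforward preserves purity. Pushforward along a closed immersion and pullback to an affine space both preserve and reflect it (see \cite[\S 5.1]{BBD}). Finally, Definition~\ref{defn:pure} passes to direct summands.
\end{proof}

\subsection{Equal characteristic}

The following is our only source of information about weights.

\begin{thm}\label{thm:gabber}(Gabber, \cite[Theorem 5.1.2]{BB})
Let $B$ be a finitely generated $k[t]$-algebra such that $B[1/t]$ is smooth over $k[t^{\pm1}]$. Then the $\O_\infty$-algebra $B\otimes_{k[t]}\O_\infty$ is good.\footnote{The reference treats unipotent nearby cycles, with a shifted normalization. One applies it after a finite cover of the base curve that makes the inertia action unipotent, and uses Remark~\ref{rmk:extension}.}
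\end{thm}

\section{Highly ramified fibers}

Here we transfer Theorem~\ref{thm:gabber} from the curve $\pi=0$ in $\Spec\O[t]$ to the curves $\pi=t^e$, which are tangent to it to high order when $e$ is large.

\subsection{Blowing up the base}

For $b\geq1$, put $u_b=\pi/t^b$, and let $R_b$ be the henselization of $\O[t,u_b]\subset K(t)$ at the maximal ideal $(t,u_b)$. It is a regular local ring of dimension two with parameters $t,u_b$. The maps $R_b\to R_{b+1}$ are local. With the convention $t^\infty=0$, we have
\begin{equation}\label{eqn:traits}
R_b/(u_b-t^{e-b})=\O_e\qquad\text{for }b<e\le\infty.
\end{equation}

\begin{lemma}\label{lemma:base}\leavevmode
\begin{enumerate}
\item Let $S'\to\Spec\O[t]$ be proper and birational. Then $\Spec R_a\to\Spec\O[t]$ lifts to $S'$ for some $a$.
\item Let $U'\to\Spec R_a^\sh[1/t]$ be a finite \'etale surjection. Then there are $b\geq a$ and a finite flat $R_b$-algebra $R$ with the following properties: $R$ is regular local with parameters $\tau,u_b$; the element $t$ is a unit times a power of $\tau$; and $U'$ has a section over $R^\sh[1/t]$.
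\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the union of the local rings $\O[t,u_b]_{(t,u_b)}$. Any nonzero element of $\O[t]$ can be written as
\[
\pi^i(t^jw+\pi f)=\pi^it^j(w+tu_{j+1}f),\qquad w,f\in\O[t],\quad w(0)\in\O^\times,
\]
and the last factor is a unit of $V$. For all $i,j\in\Z$, either $\pi^it^j$ or its inverse lies in $V$. So $V$ is a valuation ring of $K(t)$. Part (1) follows from the valuative criterion of properness, since $S'$ is finitely presented.

The ring $V^\sh=\varinjlim R_b^\sh$ is a henselian valuation ring, and hence so is its localization $V^\sh[1/t]$. The latter has residue field $F=\O_\infty^\sh[1/t]$. The cover $U'$ has a point over a finite separable extension $F'$ of $F$. This extension is totally ramified, so it is defined by an Eisenstein polynomial. Lift that polynomial to
\[
E=\tau^m+t\,w(\tau)\in V^\sh[\tau],\qquad \deg w<m,\quad w(0)\text{ a unit}.
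\]
Then $V^\sh[1/t][\tau]/(E)$ is a henselian local ring with residue field $F'$, so $U'$ has a section over it. For large $b$, the polynomial $E$ is defined over $R_b^\sh$ and the section is defined over $R_b^\sh[1/t][\tau]/(E)$. The coefficients of $w$ lie in a finite \'etale local $R_b$-algebra $R'\subset R_b^\sh$. Put $R=R'[\tau]/(E)$. This is a local ring of dimension two in which $w(\tau)$ is a unit. So $t$ is a unit times $\tau^m$, and the maximal ideal is $(\tau,u_b)$.
\end{proof}

\subsection{Nearby cycles over a general base}

Let $Z\to S$ be a morphism of finite type, with $S$ an integral noetherian $\Z[1/\ell]$-scheme. Let $T$ be a strictly local $S$-scheme, and let $z$ be a geometric point of the closed fiber of $Z_T$. We write $(Z_T)_{(z)}$ for the strict localization and put
\[
M_z(T)=\rR\big((Z_T)_{(z)}\to T\big)_*\F_\ell.
\]
If $T$ is a trait, the geometric generic stalk of $M_z(T)$ is the stalk at $z$ of the usual nearby cycles. In general, $M_z(T)$ is the restriction to $z\overleftarrow{\times}_TT=T$ of Deligne's nearby cycles complex on the oriented product $Z_T\overleftarrow{\times}_TT$.

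\begin{thm}\label{thm:orgogozo}(Orgogozo, \cite[Th\'eor\`emes 2.1 and 8.1]{Org})
There is a proper birational map $S'\to S$ such that Deligne's nearby cycles complex of $\F_\ell$ for $Z_{S'}\to S'$ is bounded, constructible, and compatible with every base change. In particular, for every strictly local $S'$-scheme $T$:
\begin{enumerate}
\item each $M_z(T)$ is bounded and constructible, and its formation commutes with local maps $T'\to T$ of strictly local schemes;
\item for each $y\in T$, a single open subgroup of the absolute Galois group of $y$ acts trivially on $\mathcal H^i(M_z(T))_{\overline y}$ for all $i$ and $z$.
\end{enumerate}
\end{thm}

To deduce (2), note that these groups are the stalks of finitely many constructible sheaves on the closed fiber of $Z_T$, each with a continuous action of the Galois group of $y$.

\subsection{Comparison with characteristic $p$}

\begin{prop}\label{prop:ramified}
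Let $B$ be a finitely generated $\O[t]$-algebra such that $B[1/t]$ is smooth over $\O[t^{\pm1}]$. Then the $\O_e$-algebra $B/(t^e-\pi)$ is good for all sufficiently large $e$.
\end{prop}

\begin{proof}
Put $Z=\Spec B$, and let $Z_0$ be its geometric fiber over $t=\pi=0$. By Lemma~\ref{lemma:base}(1), we can choose $a$ so that Theorem~\ref{thm:orgogozo} applies to $T=\Spec R_a^\sh$. Put $U=T[1/t]$. Below, $z$ runs over the geometric points of $Z_0$.

\smallskip
\emph{Step 1. The cohomology sheaves of $M_z(T)$ are locally constant on $U$.} Let $T^+$ be the normalization of $T$ in an algebraic closure of its function field. It is strictly local. Let $\iota\colon\xi\to U^+=T^+[1/t]$ be the generic point. The local rings of $U^+$ are strictly henselian with algebraically closed fraction field, so $\rR\iota_*$ takes constant sheaves to constant sheaves.

The scheme $W=(Z_{T^+})_{(z)}[1/t]$ is a cofiltered limit of smooth affine $U^+$-schemes. So smooth base change gives $\rR(W_\xi\to W)_*\F_\ell=\F_\ell$. Therefore
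\[
M_z(T)|_{U^+}=M_z(T^+)|_{U^+}=\rR\iota_*\rR\Gamma(W_\xi,\F_\ell)
\]
has constant cohomology sheaves. Specializations lift along the integral surjection $U^+\to U$. Hence all specialization maps of the constructible sheaves $\mathcal H^i(M_z(T))|_U$ are bijective, and these sheaves are locally constant.

\smallskip
\emph{Step 2. A common quotient of the Galois groups.} Since $U$ is normal, Theorem~\ref{thm:orgogozo}(2) at its generic point shows that one finite \'etale cover $U'\to U$ trivializes all the sheaves of Step 1. Choose $b$, $R$ and $\tau$ for this cover as in Lemma~\ref{lemma:base}(2), and let $k'$ be the residue field of $R$. Put
\[
\widetilde U=\varprojlim_r\Spec R^\sh[\tau^{1/\ell^r}][1/\tau].
\]
This is a pro-\'etale Galois cover of $\Spec R[1/\tau]$ with group $\Gamma=\Z_\ell(1)\rtimes G_{k'}$.

Each $R^\sh[\tau^{1/\ell^r}]$ is regular and strictly local, with parameters $\tau^{1/\ell^r},u_b$. By absolute purity \cite[Theorem 2.1.1]{Fuj}, the complement of a regular divisor in such a scheme has cohomology $\F_\ell$ in degree $0$, $\F_\ell(-1)$ in degree $1$, and zero otherwise. The group in degree $1$ is generated by the Kummer class of $\tau^{1/\ell^r}$, which dies at the next level. Thus
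\begin{equation}\label{eqn:acyclic}
\rR\Gamma(\widetilde U,\F_\ell)=\F_\ell.
\end{equation}

For $b<e\le\infty$, put $\O'_e=R/(u_b-t^{e-b})$. This is a discrete valuation ring with uniformizer $\tau$ and residue field $k'$, and it is finite flat over $\O_e$ by \eqref{eqn:traits}. Its fraction field $F_e$ is separable over that of $\O_e$; for $e=\infty$ this holds by the construction of $R$. The fiber of $\widetilde U$ over $F_e$ is the spectrum of the field $F_e^{\mathrm{nr}}(\tau^{1/\ell^\infty})$. So a geometric point $\overline\eta_e$ of this fiber gives a surjection $G_{F_e}\to\Gamma$. It is compatible with the maps to $G_{k'}$, and it restricts to $t_\ell$ on inertia.

\smallskip
\emph{Step 3. The nearby cycles over $\O'_e$ do not depend on $e$.} Consider the maps $i\colon Z_0\to Z_{R^\sh}$ and $j\colon Z_{\widetilde U}\to Z_{R^\sh}$. For $\Lambda=\Z/\ell^r\Z$, the complex $i^*\rR j_*\Lambda$ is $\Gamma$-equivariant. Restriction to $\overline\eta_e$ gives $G_{F_e}$-equivariant maps
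\begin{equation}\label{eqn:compare}
i^*\rR j_*\Lambda\longrightarrow\rR\Psi_{Z_{\O'_e}}\Lambda\qquad(b<e\le\infty),
\end{equation}
compatibly with $r$. We claim that they are isomorphisms. By d\'evissage we may take $\Lambda=\F_\ell$. By Theorem~\ref{thm:orgogozo}(1), the stalk of \eqref{eqn:compare} at $z$ is then the restriction map
\[
\rR\Gamma\big(\widetilde U,M_z(T)|_{\widetilde U}\big)\longrightarrow M_z(T)_{\overline\eta_e}.
\]
The cohomology sheaves of $M_z(T)$ are constant on $\widetilde U$ by the choice of $R$. So this map is an isomorphism by \eqref{eqn:acyclic}.

Passing to $\Q_\ell$-coefficients, we find that the nearby cycles over all the rings $\O'_e$ come from one $\Gamma$-equivariant complex on $Z_0$. In particular, they have the same monodromy operator and the same action of a Frobenius lift in $\Gamma$. They are monodromy-pure of weight $0$ for $e=\infty$, by Theorem~\ref{thm:gabber} and Remark~\ref{rmk:extension}. Hence they are so for every $e>b$, and Remark~\ref{rmk:extension} descends this from $\O'_e$ to $\O_e$.
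\end{proof}

\section{The local weight-monodromy theorem}

The bound on $e$ in Proposition~\ref{prop:ramified} depends on the family $B$. So it is not enough to realize a given algebra as a fiber of some family. In this section we use Frobenius to increase $e$ while keeping the family fixed.

\subsection{A Frobenius construction}

\begin{defn}
A \emph{model of $\A^n$} is a finitely generated $\O$-algebra $A$ with $\O[x]\subset A\subset K[x]$.
\end{defn}

In this subsection, $e$ runs over the powers of $q$. Choose compatible $q$-power roots of $\pi$ and of the $x_i$, so that the rings $K(\pi^{1/e})[x^{1/e}]$ form an increasing chain. Put $P=\O[t^{\pm1},x]$, and define $\O$-algebra maps
\begin{align*}
\theta_e&\colon P\to K(\pi^{1/e})[x^{1/e}],& t&\mapsto\pi^{1/e},& x_i&\mapsto x_i^{1/e},\\
\varphi&\colon P\to P,& t&\mapsto t^q,& x_i&\mapsto x_i^q.
\end{align*}
The map $\theta_e$ is surjective with kernel $(t^e-\pi)$. We have $\theta_e=\theta_{qe}\circ\varphi$, and $\varphi(f)\equiv f^q\pmod{\pi P}$ for all $f\in P$.

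\begin{lemma}\label{lemma:frobenius}
Let $A$ be a model of $\A^n$. Then there is a finitely generated $\O$-algebra $B$ with $\O[t,x]\subset B\subset P$ such that, for all large $e$, the ring $\theta_e(B)$ contains $A$ and is finite over it.
\end{lemma}

\begin{proof}
Put $\varpi=\pi^{1/q}$. The assertion makes sense for any subring $A\subset K(\varpi)[x]$, and it suffices to prove it for $A[\varpi]$. It holds for $\O[\varpi,x]$, with $B=\O[t,x]$. The ring $A[\varpi]$ is obtained from $\O[\varpi,x]$ in finitely many steps, each of which adjoins $h/\varpi$ for an element $h$ of the previous ring. So it suffices to show that, if $B$ works for a ring $A$ and $h\in A$, then some $B[g]$ works for $A[h/\varpi]$.

Choose $c$ so large that, with $u=\pi/t^c$, we have $\varphi(f)-f^q\in u\,\O[t,x]$ for all $f$ in a finite set of generators of $B$. Then
\begin{equation}\label{eqn:congruence}
\varphi(B)\subset B[u],\qquad\text{and}\qquad\varphi(f)-f^q\in uB[u]\quad\text{for all }f\in B.
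\end{equation}
Indeed, $B[u]/uB[u]$ is a $k$-algebra. So $\varphi$ and $f\mapsto f^q$ both define $\O$-algebra maps from $B$ to it, and they agree on the generators.

Fix a power $e_0\geq\max(c,q)$ of $q$ such that $\theta_e(B)$ is a finite extension of $A$ for all $e\geq e_0$. Choose $f\in B$ with $\theta_{e_0}(f)=h$, and put
\[
g=f/t^{e_0/q},\qquad g_e=\theta_e(g).
\]
Then $g_{e_0}=h/\varpi$, and \eqref{eqn:congruence} gives $\varphi(g)-g^q\in ut^{-e_0}B[u]$.

Now let $e\geq e_0$. Since $c+e_0\le qe$, the map $\theta_{qe}$ sends both $u$ and $ut^{-e_0}$ into $\O[\pi^{1/qe}]\subset\theta_{qe}(B)$. Applying it to $\varphi(B)$ and to $\varphi(g)-g^q$, we get
\[
\theta_e(B)\subset\theta_{qe}(B),\qquad g_e-g_{qe}^{\,q}\in\theta_{qe}(B).
\]
Thus $\theta_{qe}(B)[g_{qe}]$ contains $\theta_e(B)[g_e]$ and is finite over it. So the rings $\theta_e(B[g])$ for $e\geq e_0$ form a chain of finite extensions. The first of them is $\theta_{e_0}(B)[h/\varpi]$, which is a finite extension of $A[h/\varpi]$.
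\end{proof}

\begin{cor}\label{cor:models}
Every model $A$ of $\A^n$ is good.
\end{cor}

\begin{proof}
Take $B$ as in Lemma~\ref{lemma:frobenius}, and let $e$ be large. Since $B[1/t]=P$, Proposition~\ref{prop:ramified} shows that $B/(t^e-\pi)$ is good. Consider the maps of $\O_e$-algebras
\[
B/(t^e-\pi)\longrightarrow\theta_e(B)\longleftarrow A\otimes_\O\O_e.
\]
The first is surjective, and it is an isomorphism on generic fibers. The second is finite, and on generic fibers it is the free extension $K(\pi^{1/e})[x]\subset K(\pi^{1/e})[x^{1/e}]$. By Lemma~\ref{lemma:formal}(2) and (3), $A\otimes_\O\O_e$ is good. So $A$ is good by Remark~\ref{rmk:extension}.
\end{proof}

\subsection{Mixed characteristic}

It remains to relate a smooth affinoid to a model of affine space. We do this by thickening it in the normal directions.

\begin{lemma}\label{lemma:tube}
Let $\Spf A$ be an admissible formal $\O$-scheme whose generic fiber is smooth, with stably free cotangent bundle of rank $d$. Then there are $n\geq d$, a model $A'$ of $\A^n$, and a surjection
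\[
\widehat{A'}\longrightarrow A\langle y_1,\dots,y_{n-d}\rangle
\]
that induces an open immersion of spectra after inverting $\pi$.
\end{lemma}

\begin{proof}
Write $A=\O\langle x\rangle/J$. By smoothness, the conormal sequence
\[
0\to J_K/J_K^2\to A_K^n\to\Omega^1_{A_K}\to0
\]
is split exact, so $J_K/J_K^2$ is stably free. Adding a variable that maps to $0\in A$ adds a free summand to this module. So we may assume that it is free, with basis $f_1,\dots,f_{n-d}\in J$. The Jacobian matrix of the $f_i$ has a right inverse over $A_K$. Clearing denominators, we find $a\geq0$ and $v_1,\dots,v_{n-d}\in A^n$ with $\nabla f_i\cdot v_j=\pi^a\delta_{ij}$. Define
\[
h\colon\O\langle x\rangle\to A\langle y\rangle,\qquad x\mapsto x+\pi^{a+1}\sum_jy_jv_j.
\]
Since $f_i$ vanishes in $A$, Taylor's formula gives $h(f_i)\equiv\pi^{2a+1}y_i\pmod{\pi^{2a+2}}$.

Choose polynomials $g_i\in\O[x]$ with $g_i\equiv f_i\pmod{\pi^{2a+2}}$, and let $A'\subset K[x]$ be generated over $\O[x]$ by the elements $g_i/\pi^{2a+1}$. Then $h$ induces a map $\widehat{A'}\to A\langle y\rangle$. Modulo $\pi$, it sends $x_i$ to $x_i$ and $g_i/\pi^{2a+1}$ to $y_i$. So it is surjective, by completeness.

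The ring $\widehat{A'}[1/\pi]$ is the ring of functions on the Weierstrass domain $\{|g_i|\le|\pi|^{2a+1}\}$ in $\mathbf D^n_K$. It is therefore regular of pure dimension $n$, and so is its quotient $A_K\langle y\rangle$. Hence the spectrum of the quotient is a union of connected components.
\end{proof}

\begin{thm}\label{thm:main}
Let $\X$ be an admissible formal $\O$-scheme with smooth generic fiber. Assume that every point of $\X$ has an \'etale neighborhood $\mathfrak U$ such that $\Omega^1_{\mathfrak U_\eta}$ is stably free; this holds if $\mathfrak U_\eta$ is \'etale over $\mathbf D^d_K$. Then $\rR\Psi_\X\Q_\ell$ is monodromy-pure of weight $0$.
\end{thm}

\begin{proof}
The conclusion is \'etale local, so we may take $\X=\Spf A$ as in Lemma~\ref{lemma:tube}. The ring $\widehat{A'}$ given by that lemma is good by Corollary~\ref{cor:models}. Then $A\langle y\rangle$ is good by Lemma~\ref{lemma:formal}(2), and $A$ is good by Lemma~\ref{lemma:formal}(1).
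\end{proof}

\section{Arbitrary formal models}

The proof of Theorem~\ref{intro:main} is now complete. To remove its hypothesis, we use that goodness descends along finite flat covers, while ramified covers change the tangent bundle.

\subsection{Stably parallelizable covers}

\begin{prop}\label{prop:cover}
Let $X$ be a smooth connected affine variety over a field of characteristic $0$. Then there is a finite flat surjection $Y\to X$ such that $Y$ is smooth and its tangent bundle $T_Y$ is stably free.
\end{prop}

\begin{proof}
Put $d=\dim X$. We omit pullbacks of bundles from the notation.

\smallskip
\emph{Step 1. Splitting the tangent bundle.} Embed $X$ in $\A^n$ with normal bundle $\mathcal N$, so that $T_X\oplus\mathcal N\simeq\O_X^n$. Let $F\to X$ parametrize pairs of complete flags in $T_X$ and $\mathcal N$, and let $L_1,\dots,L_n$ be the graded pieces of the two universal flags. For $\lambda\in\Z^n$, we call $L^\lambda=\bigotimes L_i^{\lambda_i}$ a \emph{monomial}. On $F$, both $T_X$ and $T_{F/X}$ are iterated extensions of monomials. The Pl\"ucker and Segre embeddings give a closed immersion $F\subset X\times\mathbf P^r$ for which $\O(1)$ is a monomial.

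Fix $m>d$. Containing a given subvariety of $\mathbf P^r$ of positive dimension imposes at least $m+1$ linear conditions on hypersurfaces of degree $m$. The fibers of $F\to X$ vary in a family of dimension $d$. So, as long as they have positive dimension, a general hypersurface of degree $m$ contains no irreducible component of any geometric fiber. By Bertini's theorem, it also cuts out a smooth divisor on $F$.

Repeating this $\dim F-d$ times, we get a smooth $Y\subset F$ of pure dimension $d$ that is finite and surjective over $X$, and therefore flat over $X$. Its normal bundle in $F$ is a sum of copies of $\O(m)$. Hence $[T_Y]\in K_0(Y)$ is an integer combination of monomials. Since $Y$ is affine, we also have $\bigoplus L_i\simeq\O_Y^n$.

\smallskip
\emph{Step 2. A calculation in $K_0(Y)$.} Let $\Sigma$ be the additive monoid generated by the classes $[M]-[M^m]$, for all monomials $M$ and all $m\geq1$. We claim that $d-[T_Y]\in\Sigma$.

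Taking exterior powers of $\bigoplus L_i\simeq\O_Y^n$ shows that the elementary symmetric polynomials take the same values at $([L_1],\dots,[L_n])$ as at $(1,\dots,1)$. The same then holds for all symmetric Laurent polynomials. In particular,
\[
\sum_{w\in S_n}\big([L^{w\lambda}]-[L^{mw\lambda}]\big)=0.
\]
So each generator of $\Sigma$ has an inverse in $\Sigma$, and $\Sigma$ is a group.

Let $M$ be a monomial. If $M^{-1}$ is generated by $s\geq1$ sections, the Koszul complex gives $(1-[M])^s=0$. Expanding, and using $[M^m]\equiv[M]$ modulo $\Sigma$ for $m\geq1$, we get $1-[M]\in\Sigma$. So $\Sigma$ contains every integer combination of monomials of rank $0$. This proves the claim.

\smallskip
\emph{Step 3. Cyclic covers.} Let $M$ be a line bundle on a smooth affine variety $Y$, and let $m\geq1$. By Bertini's theorem, $M^m$ has a section $\sigma$ that is transverse to the zero section. The divisor $Y'=\{w^m=\sigma\}$ in the total space of $M$ is then smooth, and it is finite flat of degree $m$ over $Y$. Its normal bundle is $M^m$, so
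\[
[T_{Y'}]=[T_Y]+[M]-[M^m]\quad\text{in }K_0(Y').
\]
By Step 2, we can write $d-[T_Y]=\sum_i([M_i]-[M_i^{m_i}])$. Apply the construction successively to the pairs $(M_i,m_i)$. The result is a smooth affine variety whose tangent bundle has class $d$ in $K_0$, and is therefore stably free.
\end{proof}

\subsection{Proof of the conjecture}

\begin{thm}\label{thm:all}
For every admissible formal $\O$-scheme $\X$ with smooth generic fiber, $\rR\Psi_\X\Q_\ell$ is monodromy-pure of weight $0$.
\end{thm}

\begin{proof}
We may assume that $\X$ is affine. By Elkik's theorem (\cite[Th\'eor\`eme 7]{Elk}, in the form \cite[Theorem 3.1.3]{Tem}), we then have $\X=\Spf\widehat A$ for a flat, finitely generated $\O$-algebra $A$ with $A_K$ smooth. By Lemma~\ref{lemma:formal}(3), we may replace $A$ by the product of its images in the connected factors of $A_K$. So we may assume that $X=\Spec A_K$ is connected.

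Let $Y\to X$ be as in Proposition~\ref{prop:cover}. Choose finitely many generators of the $A_K$-algebra $\Gamma(Y,\O_Y)$, and multiply them by a power of $\pi$ to make them integral over $A$. They generate a finite $A$-algebra $A'$ with $\Spec A'_K=Y$. The generic fiber of $\Spf\widehat{A'}$ is an affinoid open in $Y^{\mathrm{an}}$, so it is smooth with stably free cotangent bundle. Thus $A'$ is good by Theorem~\ref{thm:main}, and $A$ is good by Lemma~\ref{lemma:formal}(3).
\end{proof}

\end{document}
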